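\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{On the Optimal Lower Bound of the Second Chern Classes for Manifolds with Nef Anticanonical Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\ord}{\operatorname{ord}}
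\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety with $-K_X$ nef. We prove that $c_2(X)-\gamma c_1(X)^2$ is non-negative on all products of nef divisors, where
$\gamma=\frac12\bigl(1-\frac1{2^2}-\frac1{3^2}-\frac1{7^2}-\frac1{43^2}-\cdots\bigr)=0.30896\ldots$
is formed from the Sylvester numbers. No larger constant works in all dimensions. In each fixed dimension we determine the best constant up to a doubly exponentially small error.
\end{abstract}

\section{Introduction}

A sign condition on the first Chern class of a projective variety forces inequalities on the second one. On the minimal side of the Minimal Model Program, Miyaoka proved that $3c_2-c_1^2$ is non-negative on products of nef divisors (cf.\ \cite{myo}). This paper determines the constant which replaces $3$ for manifolds with nef anticanonical divisors.

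Xie proved that $c_2(X)$ is pseudo-effective for a smooth projective threefold with $-K_X$ nef, under an assumption ${\rm (AD_{III})}$ on certain extremal contractions (cf.\ \cite{xie}). Ou removed this assumption, and proved in every dimension that $c_2(X)$ is non-negative on products of nef divisors (cf.\ \cite{ou}). Lower bounds in terms of $c_1^2$ were then obtained for weak Fano varieties and for Fano varieties of Picard number one (cf.\ \cite{ijl}, \cite{ll}). Recently H.~Liu proved that $c_2-\frac14c_1^2$ is non-negative on products of nef divisors whenever $-K_X$ is nef, even for the orbifold Chern class of a canonical variety (cf.\ \cite{liu}).

Define integers by $t_0=1$, $s_j=t_j+1$ and $t_{j+1}=t_js_j$. Thus $(s_j)=(2,3,7,43,\ldots)$ is the Sylvester sequence, and $1/t_j=1/s_j+1/t_{j+1}$. Put
\[ \tau_n=\sum_{j=0}^{n-1}\frac1{s_j^2},\qquad \gamma_n=\frac{1-\tau_n}2,\qquad \gamma=\lim_{n\to\infty}\gamma_n=0.30896\ldots \]

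\begin{thm}[Main Theorem]\label{main}
Let $n\geq3$.

{\rm (i)} Let $X$ be a smooth projective $n$-fold with $-K_X$ nef. Then for all nef divisors $H_1,\ldots,H_{n-2}$,
\[ \bigl(c_2(X)-\gamma_nc_1(X)^2\bigr).H_1\cdots H_{n-2}\geq0. \]

{\rm (ii)} There is a smooth toric $n$-fold $X$ with $-K_X$ nef and big such that
\[ c_2(X).c_1(X)^{n-2}<\bigl(\gamma_n+t_{n-1}^{-2}\bigr)c_1(X)^n. \]
Hence $\gamma$ is the largest constant for which the inequality in {\rm (i)} holds in all dimensions.
\end{thm}

For threefolds, (i) says that the 1-cycle $c_2(X)-\frac{1091}{3528}c_1(X)^2$ is pseudo-effective. Surfaces with $-K$ nef satisfy $3c_2\geq c_1^2$ by their classification. By contrast, Proposition \ref{three} gives a smooth weak Fano threefold on which $3c_2-c_1^2$ is not pseudo-effective.

The proof begins as in \cite{liu}. We take the maximal destabilizing subsheaf $\GG$ of an Atiyah extension of $\TT_X$, and use as a boundary the divisor along which its image in $\TT_X$ is not saturated. The main idea is to iterate this construction. As long as the inequality is in doubt, we obtain a tower of $\PP^1$-fibrations $X\dashrightarrow Y_1\dashrightarrow Y_2\dashrightarrow\cdots$ with distinguished sections, and a gap property forces the log discrepancies of these sections to be exactly $1,\frac12,\frac16,\frac1{42},\ldots$ The divisors of $X$ lying over the sections produce error terms. We absorb them by studying the double fibers of the first fibration, using the smoothness of $X$. The first value $\frac12$ is familiar from canonical conic bundles (cf.\ \cite{hjl}), and Sylvester numbers are known to be extremal for reflexive simplices (cf.\ \cite{nill}).

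In \S \ref{S2}, we collect the known results to be used, divide the proof according to the rank of $\GG$, and give an application. The case of rank two is treated in \S \ref{S3}. The case of rank one is prepared in \S \ref{S4} and settled in \S \ref{S5}. The examples are in \S \ref{S6}.

All varieties are defined over $\C$. For the Minimal Model Program we follow \cite{km}.

\section{Preliminaries and application}\label{S2}

Until the end of \S \ref{S5}, $X$ is a smooth projective variety of dimension $n\geq3$ and $L=-K_X$ is nef. By continuity and homogeneity, we may assume that the $H_i$ are very ample. Put $\beta=H_1\cdots H_{n-2}$. If $L^2.\beta=0$, then Theorem \ref{main}(i) is Ou's inequality $c_2(X).\beta\geq0$ (cf.\ \cite{ou}, Corollary 1.5). So we assume that $L^2.\beta>0$.

\begin{defn}
For $\Q$-divisors $D,D'$ and a coherent sheaf $\VV$ on $X$, put
\[ \ip D{D'}=\frac{D.D'.\beta}{L^2.\beta},\qquad \deg D=\ip DL,\qquad q(\VV)=\frac{(c_1(\VV)^2-2c_2(\VV)).\beta}{L^2.\beta}. \]
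The slopes $\mu,\mu_{\min},\mu_{\max}$ are taken with respect to $\deg$.

A fibration is a surjective morphism with connected fibers between smooth projective varieties. A prime divisor is horizontal if it dominates the base, and vertical otherwise. Divisorial valuations are normalized to have value group $\Z$. For a smooth variety $Y$ and a $\Q$-divisor $\Delta$, not necessarily effective, $A(v)$ denotes the log discrepancy of $v$ with respect to $(Y,\Delta)$. We set $A(cv)=cA(v)$ for $c>0$.
\end{defn}

Our goal is the inequality $q(\TT_X)\leq\tau_n$. Pseudo-effective divisors have non-negative degree, and $\ip D{D'}\geq0$ for distinct prime divisors. The Hodge index theorem gives $\ip DD\leq(\deg D)^2$. The function $q$ is additive in exact sequences, and non-negative on sheaves supported in codimension at least two. In particular, a torsion-free sheaf of rank one with first Chern class $D$ has $q\leq\ip DD$.

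\begin{thm}\label{known}
The following statements hold.

{\rm (i)} $\mu_{\min}(\TT_X)\geq0$ {\rm (cf.\ \cite{ou}, Theorem 1.3)}.

{\rm (ii)} A semistable torsion-free sheaf $\VV$ of rank $r$ on $X$ satisfies $(2rc_2(\VV)-(r-1)c_1(\VV)^2).\beta\geq0$ {\rm (cf.\ \cite{myo}, \S 4, and \cite{la})}.

{\rm (iii)} A foliation $\FF\subset\TT_X$ with $\mu_{\min}(\FF)>0$ has algebraic leaves, and the closure of a general leaf is rationally connected {\rm (cf.\ \cite{cp}, Theorem 1.1)}.

{\rm (iv)} Let $\HH$ be the foliation defined by a fibration $Y\to Y'$ with general fiber $\Sigma$. Let $B\geq0$ and $N$ be $\Q$-divisors on $Y$, with $(\Sigma,B|_\Sigma)$ log canonical and $N$ nef. If $(K_Y+B+N)|_\Sigma$ is pseudo-effective, then so is $K_\HH+B+N$ {\rm (cf.\ \cite{dr}, Proposition 4.1, and \cite{ou}, Proposition 3.1)}.

{\rm (v)} Let $Y\to Y'$ be a fibration with $\dim Y'>0$. Let $\Delta$ be a $\Q$-divisor with effective horizontal part, such that $-(K_Y+\Delta)$ is nef and $A>0$. Then, after replacing $Y'$ by a higher smooth model, there is a $\Q$-divisor $\Delta'$ such that $-(K_{Y'}+\Delta')$ is nef and the log discrepancies of $(Y',\Delta')$ are
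\[ A'(w)=\min\{A(v)/e\ :\ v|_{\C(Y')}=ew,\ e\geq1\} \]
{\rm (cf.\ \cite{fi}, Theorem 1.4)}.
\end{thm}

\begin{proof}
For (i), approximate $L$ by ample divisors. The references for (iv) treat the case $N=0$ and $\kappa(\Sigma,(K_Y+B)|_\Sigma)\geq0$. Apply them after adding to $B$ a general effective $\Q$-divisor equivalent to $N+\eta H$, where $H$ is ample, and let $\eta\to0$. Statement (v) is the canonical bundle formula for the generalized sub-pair with boundary $\Delta$ and nef part $-(K_Y+\Delta)$.
\end{proof}

Put $\psi(y)=y^2+(1-y)^2$.

\begin{lem}\label{hn}
Let $\VV$ be a torsion-free sheaf of degree $r$ with $\mu_{\min}(\VV)\geq0$.

{\rm (i)} If $\mu_{\max}(\VV)\leq yr$ with $\frac12\leq y\leq1$, then $q(\VV)\leq\psi(y)r^2$.

{\rm (ii)} If $r=1$ and $\mu_{\max}(\VV)\leq\frac5{12}$, then $q(\VV)\leq\frac38$.
\end{lem}

\begin{proof}
Let $x_i$ be the Harder--Narasimhan slopes of $\VV$, repeated according to the ranks. Theorem \ref{known}(ii) and the Hodge index theorem give $q(\VV)\leq\sum x_i^2$. The $x_i$ are non-negative with sum $r$. By convexity, the largest values of $\sum x_i^2$ occur at $(yr,(1-y)r,0,\ldots)$ and $(\frac5{12},\frac5{12},\frac2{12},0,\ldots)$, respectively.
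\end{proof}

For a line bundle $\NN$ on $X$, let $\EE(\NN)$ be the sheaf of differential operators $\NN\to\NN$ of order at most one. It carries a Lie bracket, and the symbol map gives the Atiyah sequence
\[ 0\to\OO_X\to\EE(\NN)\to\TT_X\to0. \]
Fix an ample line bundle $\NN_0$, and let $\GG$ be the maximal destabilizing subsheaf of $\EE(\NN_0)$.

\begin{prop}\label{cases}
Either $q(\TT_X)<\tau_n$, or $\mu(\GG)>\frac5{12}$ and $\rk\GG\leq2$.
\end{prop}

\begin{proof}
The sheaf $\EE(\NN_0)$ has degree $1$, non-negative minimal slope, and the same $q$ as $\TT_X$. In particular $\deg\GG\leq1$. Now use Lemma \ref{hn}(ii) and $\tau_n\geq\tau_3=\frac{673}{1764}>\frac38$.
\end{proof}

As an application, the Main Theorem sharpens the Riemann--Roch estimate behind the effective non-vanishing in \cite{xie}, Proposition 2.6.

\begin{prop}
Let $X$ be a smooth projective threefold with $-K_X$ nef, and $D$ a nef divisor with $D-K_X$ big. Then
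\[ h^0(X,D)\geq\frac16D^3-\frac14D^2.K_X+\frac{4619}{42336}D.K_X^2+\chi(\OO_X). \]
\end{prop}

\begin{proof}
Kawamata--Viehweg vanishing gives $h^0(X,D)=\chi(X,D)$. Apply Theorem \ref{main}(i) to the term $\frac1{12}D.(c_1^2+c_2)$ of the Riemann--Roch formula.
\end{proof}

\section{Proof of the case $\rk\GG=2$}\label{S3}

The next lemma adapts the classical adjunction argument showing that no log canonical threshold in dimension two lies in $(\frac56,1)$ (cf.\ \cite{ko}).

\begin{lem}\label{surface}
Let $\Sigma$ be a smooth projective surface, $E$ a big reduced divisor with simple normal crossings, and $M$ a nef Cartier divisor. If $K_\Sigma+E+M$ is big, then $K_\Sigma+E+\frac56M$ is pseudo-effective.
\end{lem}

\begin{proof}
Otherwise the $(K_\Sigma+E+\frac56M)$-MMP $g:\Sigma\to\Sigma'$ ends with a Mori fiber space. Put $E'=g_*E$ and $M'=g_*M$. The images of $M$ remain nef, so every step is $(K+E)$-negative and $(\Sigma',E')$ is dlt. Both $E'$ and $K_{\Sigma'}+E'+M'$ are big.

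If the base is a curve, then a general fiber $l$ satisfies $E'.l=1$ and $1<M'.l<\frac65$. This is impossible since $M'.l$ is an integer. So $\Sigma'$ has Picard number one, $M'$ is ample, and $K_{\Sigma'}+E'+cM'\equiv0$ for some $c\in(\frac56,1)$.

Let $C$ be a component of $E'$. It is smooth, and we identify it with its strict transform. There are exceptional $\Q$-divisors $N,R\geq0$ with
\[ g^*M'=M+N,\qquad g^*(K_{\Sigma'}+E')=K_\Sigma+E-R-\tfrac56N. \]
The different $(E-C-R-\frac56N)|_C$ has coefficient $1-1/m_x$ at a point $x$. Here $m_x=\infty$ if $x$ is a node of $E'$, and otherwise $m_x$ is the order of the local class group of $\Sigma'$. Let $\nu_x$ be the coefficient of $N|_C$ at $x$. Since $(E-C)|_C$ is reduced, we have $\frac56\nu_x\leq1/m_x$. If $m_x$ is finite, then $m_xM'$ is Cartier at $x$, so $m_x\nu_x\in\Z$. Hence $\nu_x\in\{0,1/m_x\}$ in all cases. By adjunction,
\[ -\deg K_C=\sum_x\Bigl(1-\frac1{m_x}+c\nu_x\Bigr)+c\,(M.C). \]

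The right side is a sum of standard terms $1-1/m$, with $1\leq m\leq\infty$, and of terms $1-(1-c)/m\in(\frac56,1)$, with $m$ finite. There is at least one term of the second kind, because $M'.C>0$. So the sum is $2$, and there are one or two such terms. The standard terms then add up to a number in $(1,\frac76)$ or in $(0,\frac13)$. Neither interval contains a sum of standard terms.
\end{proof}

\begin{thm}\label{ranktwo}
If $\rk\GG=2$ and $\mu(\GG)>\frac5{12}$, then $q(\TT_X)<\tau_n$.
\end{thm}

\begin{proof}
Suppose first that $\GG\cap\OO_X\neq0$. Then $\OO_X\subset\GG$, and $\GG/\OO_X$ is saturated of rank one in $\TT_X$, hence invertible. Thus $c_2(\GG)=0$, and Theorem \ref{known}(ii) gives $q(\GG)\leq0$. Lemma \ref{hn}(i) with $y=1$, applied to $\EE(\NN_0)/\GG$, now gives $q(\TT_X)\leq\frac1{36}$.

It remains to exclude the case where $\GG$ embeds into $\TT_X$. The $\OO_X$-linear map $\bigwedge^2\GG\to\EE(\NN_0)/\GG$ induced by the bracket vanishes by comparison of slopes. So the saturation $\FF\subset\TT_X$ of the image of $\GG$ is a foliation, with $\mu_{\min}(\FF)>0$. It is algebraic by Theorem \ref{known}(iii).

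Let $D$ be the reduced zero divisor of $\det\GG\to\det\FF$. Outside $D$ and a closed set $W$ of codimension at least two, $\GG\to\FF$ is an isomorphism onto a subbundle of $\TT_X$. Its inverse is a flat connection on $\NN_0$ along the leaves. Choose a birational morphism $\nu:Y\to X$ such that $\FF$ is given by a fibration on $Y$, and $E=\nu^{-1}(D\cup W)\cup{\rm Exc}(\nu)$ is a simple normal crossing divisor. Let $\Sigma$ be a general fiber.

The big line bundle $\nu^*\NN_0|_\Sigma$ is flat on $\Sigma\setminus E$. Its class therefore lies in the span of the components of $E|_\Sigma$, and so $E|_\Sigma$ is big. Since $K_Y+\nu^*L$ is effective, $(K_Y+E+\nu^*L)|_\Sigma$ is big too. Apply Lemma \ref{surface} and Theorem \ref{known}(iv), and push forward to $X$. We find that $K_\FF+D+\frac56L$ is pseudo-effective. Hence $\deg\GG\leq\deg(-K_\FF-D)\leq\frac56$, a contradiction.
\end{proof}

\section{Log discrepancies on $\PP^1$-fibrations}\label{S4}

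In this section we work in the following situation.

\medskip
\noindent{\rm (S)} $\pi:Y\to Y'$ is a fibration with general fiber $\PP^1$ and foliation $\HH$, and $Z\subset Y$ is a prime divisor of degree one on the fibers. The $\Q$-divisor $M=-(K_Y+\Delta)$ is nef. The horizontal part of $\Delta$ is $(1-a)Z+B$, where $a=A(Z)>0$ and $B\geq0$.
\medskip

Put $F=\C(Y')$, and write $\C(Y)=F(z)$, where $z$ has its pole along $Z$ on the generic fiber. Fix a nonzero rational top form $\omega'$ on $Y'$, and put $\omega=dz\wedge\omega'$.

Let $v$ be a divisorial valuation of $F(z)$ which is non-trivial on $F$. Then $v|_F=ew$, where $w$ is divisorial and $e\geq1$ is an integer. Put $\tilde v=v/e$. Extend it to $\overline F(z)$, and denote the restriction to $\overline F$ again by $w$. The residue field of $v$ is transcendental over that of $w$. By factoring a function with transcendental residue, we find $x_0,x_1\in\overline F$ such that $y=(z-x_0)/x_1$ has value zero and transcendental residue. Put $\lambda=w(x_1)$. For $f\in F[z]$ with leading coefficient $f_0$, we then have
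\begin{equation}\label{roots}
\tilde v(f)=w(f_0)+\sum_{f(x)=0}\min\{\lambda,w(x-x_0)\},
\end{equation}
where roots are counted with multiplicity.

By the Hurwitz formula, $(\ord_v\omega+1)/e$ can be computed over a finite extension of $F$ containing $x_0,x_1$. There $\omega=x_1\,dy\wedge\omega'$. Hence
\begin{equation}\label{form}
(\ord_v\omega+1)/e=\lambda+\ord_w\omega'+1.
\end{equation}
Suppose that $v$ is given by a prime divisor on $Y$. The form $\pi^*\omega'$ vanishes along it to order $e(\ord_w\omega'+1)-1$, and is the contraction of $\omega$ with $\partial_z$. So, viewing $\partial_z$ as a rational section of $\HH$, we get
\begin{equation}\label{field}
\ord_v\partial_z=-e\lambda.
\end{equation}

\begin{defn}
Put $\rho=\max_{c\in F}\tilde v(z-c)\leq\lambda$ and $k(v)=e(\lambda-\rho)$. By (\ref{form}), $k(v)$ is a non-negative integer, independent of the choices made. For $\theta\in\Q$, define a valuation $u_\theta$ on $F(z)$ by
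\[ u_\theta\Bigl(\sum c_iz^i\Bigr)=\min_i\,(w(c_i)+i\theta). \]
\end{defn}

If $\theta$ has denominator $m$, then $mu_\theta$ is a divisorial valuation with $e=m$ and $\lambda=\theta$. When a single $v$ is under consideration, we translate $z$ so that $\tilde v(z)=\rho$. Multiplying $z$ by a power of a uniformizer of $w$ shifts $\rho$ by any prescribed integer.

\begin{lem}\label{half}
If $k(v)=0$, then $\tilde v=u_\rho$. In general, if $f\in F[z]$ has degree $\ell$ and leading coefficient $f_0$, then
\[ \tilde v(f)\leq u_\rho(f)+\frac\ell2(\lambda-\rho)\leq w(f_0)+\frac\ell2(\lambda+\rho). \]
\end{lem}

\begin{proof}
Since $w(x_0)\geq\rho$, the valuation $u_\rho$ is given by (\ref{roots}) with $\rho$ in place of $\lambda$. So we may assume that $\lambda>\rho$. It suffices to show that $U=\{x\in\overline F:w(x-x_0)>\rho\}$ contains at most half of the roots of $f$.

By the maximality of $\rho$, the disc $U$ does not meet $F$. Suppose that the decomposition group of $w$ preserves $U$. Since the residue characteristic is zero, the average of the orbit of $x_0$ is then a point of $U$ in the henselization of $F$. But $F$ is dense in its henselization, a contradiction. Hence $U$ has a conjugate disjoint from it, which contains equally many roots.
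\end{proof}

\begin{lem}\label{convex}
{\rm (i)} If $\theta\leq\theta'$, then $-a(\theta'-\theta)\leq A(u_{\theta'})-A(u_\theta)\leq\theta'-\theta$.

{\rm (ii)} $A(\tilde v)\geq A(u_\rho)+\frac{1-a}2(\lambda-\rho)$.

{\rm (iii)} For any finite set of vertical prime divisors $W$ on $Y$, the divisor
\[ M+B+(1+a)(K_\HH+Z)-\frac{1+a}2\sum_Wk(W)W \]
is pseudo-effective.
\end{lem}

\begin{proof}
Choose an ample $\Q$-divisor $H$, not necessarily effective, whose horizontal part is $Z$. For rational $\eta>0$, choose an effective $\Gamma\sim_\Q M+\eta H$ containing neither $Z$ nor the centers of the finitely many valuations in question. There are an integer $m>0$ and a function $f$ with
\[ \dv f=m(\dv\omega+\Delta-\eta H+\Gamma). \]
On the generic fiber we see that $f\in F[z]$ has degree $\ell=m(1+a+\eta)$. By (\ref{form}),
\[ A(\tilde v)=\lambda+\ord_w\omega'+1-\frac{\tilde v(f)}m-\eta\,\tilde v(H), \]
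and likewise for the $u_\theta$. Letting $\eta\to0$, we obtain (i) from $0\leq u_{\theta'}(f)-u_\theta(f)\leq\ell(\theta'-\theta)$, and (ii) from Lemma \ref{half}.

For (iii), consider
\[ \Theta=\dv(f_0/f)+m(B+\Gamma)+\ell(Z-\dv\partial_z). \]
The horizontal part of $\dv\partial_z$ is $2Z$, so that of $\Theta$ is zero. By (\ref{field}) and Lemma \ref{half}, the coefficient of any vertical $W$ in $\Theta$ is at least $\ell e\lambda-\frac{\ell e}2(\lambda+\rho)=\frac\ell2k(W)$. Moreover $\Theta\sim_\Q m(M+B+\eta H)+\ell(K_\HH+Z)$. Divide by $m$ and let $\eta\to0$.
\end{proof}

For a positive integer $t$, put $\Lambda_t=\{\frac1t\}\cup[\frac1t+\frac1{t^2},\infty)$. The following gap property is the source of the Sylvester numbers.

\begin{prop}\label{gap}
Assume that $a=1/t$ and that $A(v)\in\Lambda_t$ for all divisorial valuations $v$. Put $s=t+1$ and $t'=ts$, and let $A'$ be as in Theorem \ref{known}{\rm (v)}.

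{\rm (i)} $A'(w)\in\Lambda_{t'}$ for every divisorial valuation $w$ of $F$.

{\rm (ii)} If $t\geq2$, $v|_F=ew$ and $A(v)/e=1/t'$, then $A(v)=1/t$.
\end{prop}

\begin{proof}
Let $v|_F=ew$ and $\alpha=A(\tilde v)$. Arrange that $0\leq\rho<1$. Since $a\leq1$, Lemma \ref{convex} gives $A(u_\rho)\leq\alpha$ and
\[ \frac1t\leq A(u_1)\leq\alpha+1-\rho,\qquad \frac1t\leq A(u_0)\leq\alpha+\frac\rho t. \]
Write $\alpha=(1+\delta)/t'$. These inequalities become
\begin{equation}\label{position}
\frac1s-\frac\delta{t'}\leq1-\rho\leq\frac1s+\frac\delta s.
\end{equation}
In particular $\delta\geq0$, and therefore $A'(w)\geq1/t'$. Moreover $|\rho-t/s|\leq\delta/s$. By Lemma \ref{convex}(i), the divisorial valuation $su_{t/s}$ satisfies
\[ A(su_{t/s})\leq s\alpha+\delta=\frac1t+\frac{s\delta}t. \]
If $\delta<1/t'$, the right side is less than $1/t+1/t^2$. Then $A(su_{t/s})=1/t$, and so $A'(w)=1/t'$. This proves (i).

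In (ii) we have $\delta=0$, so $\rho=t/s$ by (\ref{position}). Since $A(u_\rho)\geq1/t'=\alpha$ and $a<1$, Lemma \ref{convex}(ii) forces $\lambda=\rho$. Thus $e=s$ and $A(v)=1/t$.
\end{proof}

The last lemma of this section concerns double fibers on the smooth variety $X$.

\begin{lem}\label{double}
Assume that $Y$ is birational to $X$, and let $\FF\subset\TT_X$ be the foliation defined by $\pi$. Let $D$ be a prime divisor on $X$ such that $\ord_D|_F=2w$ and $k(D)=0$. Then $\ip{c_1(\FF)}D\leq0$.
\end{lem}

\begin{proof}
Let $\varpi\in F$ be a uniformizer of $w$. By Lemma \ref{half}, we can choose $z$ so that $\ord_D=2u_{1/2}$. Then $\C(D)=\kappa(y)$, where $\kappa$ is the residue field of $w$ and $y$ is the residue of $z^2/\varpi$. By (\ref{field}), $z\partial_z$ has order zero along $D$. So it restricts to a nonzero rational section of the line bundle $\FF$ on the normalization $D^\nu$. It is enough to prove that this section vanishes along no prime divisor.

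Suppose that it vanishes along $W\subset D^\nu$, and let $\overline W\subset X$ be the image. Write $z\partial_z=g\xi$, where $\xi$ generates $\FF$ at the generic point of $\overline W$. As $\xi(\varpi)=0$, the vector field $\xi$ is tangent to every component of $\dv\varpi$, and in particular to $D$. In characteristic zero it lifts to $D^\nu$. There $\xi(y)/y=2/g$ has a pole along $W$. Hence $\ord_Wy\neq0$, and $\xi$ sends a local equation of $W$ to a unit. Since $\xi$ kills $\kappa$, it follows that $\ord_W$ is trivial on $\kappa$. Therefore $\ord_Wy=\pm1$.

It also follows that $\overline W$ is not $\xi$-invariant, since no positive power of the ideal of $W$ is stable under $\xi$. On the other hand, every component of the singular locus of ${\rm Supp}(\dv\varpi)$ is invariant. Since $\overline W$ has codimension two in $X$, this support is smooth at the generic point of $\overline W$. So $\varpi=\epsilon x^2$ there, where $\epsilon$ is a unit and $x$ is an equation of $D$. But then $y=(\epsilon^{-1}(z/x)^2)|_D$ has even order along $W$, a contradiction.
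\end{proof}

\section{Proof of the case $\rk\GG=1$}\label{S5}

Let $\varphi:X\dashrightarrow Y$ be a dominant rational map to a smooth projective variety. We always blow up $Y$ so that every prime divisor $D\subset X$ not dominating $Y$ maps onto a prime divisor $w_D\subset Y$. We write $\ord_D|_{\C(Y)}=e_Dw_D$. When $Y$ carries a divisor $\Delta$, it is replaced by its crepant pullback under such blow-ups. The pullback $\varphi^*$ preserves pseudo-effectivity.

\begin{defn}
Let $0\leq j<n$. A \emph{quotient of level $j$} consists of an algebraic foliation $\FF\subset\TT_X$ of rank $j$, a map $\varphi:X\dashrightarrow Y$ such that $\C(Y)$ is its field of first integrals, and a $\Q$-divisor $\Delta$ on $Y$, satisfying the following conditions.

(Q1) $\mu_{\min}(\FF)>0$ if $j>0$.

(Q2) $M=-(K_Y+\Delta)$ is nef, and all log discrepancies of $(Y,\Delta)$ lie in $\Lambda_{t_j}$.

(Q3) $e_DA(w_D)\leq1$ for every prime divisor $D\subset X$ not dominating $Y$.
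\end{defn}

The log discrepancies of $X$ are positive integers. So $\FF=0$, $Y=X$, $\Delta=0$ is a quotient of level $0$. For any quotient, the ramification formula reads
\begin{equation}\label{ram}
c_1(\TT_X/\FF)=-\varphi^*K_Y-\sum_D(e_D-1)D=\varphi^*M+\sum_D(1-e_DA(w_D))D,
\end{equation}
and the last sum is effective by (Q3).

Choose an ample line bundle $\NN$ on $Y$, with $\NN=\NN_0$ at level $0$. Differentiation along the fibers lifts $\FF$ to $\EE(\varphi^*\NN)$ where $\varphi$ is a morphism, hence everywhere by reflexivity. Put $\VV=\EE(\varphi^*\NN)/\FF$. The sequence
\[ 0\to\OO_X\to\VV\to\TT_X/\FF\to0 \]
shows that $\VV$ is torsion-free with $\mu_{\min}(\VV)\geq0$, and has the same degree and the same $q$ as $\TT_X/\FF$.

\begin{prop}\label{step}
Take a quotient of level $j$, and put $r=\deg\VV$. Assume that the maximal destabilizing subsheaf $\GG'$ of $\VV$ has rank one and positive degree. Then there is an algebraic foliation $\FF'\supset\FF$ of rank $j+1$ with $\mu_{\min}(\FF')>0$, defined by $\pi\circ\varphi$, where $\pi:Y\to Y'$, $\Delta$ and a prime divisor $Z$ satisfy {\rm (S)} after blowing up $Y$. Put
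\[ \DD=\{D: w_D=Z\},\qquad P=c_1(\FF'/\FF)-\sum_{D\in\DD}D,\qquad p=\deg P. \]
Then the following assertions hold.

{\rm (i)} $p\geq\deg\GG'$.

{\rm (ii)} For any finite set $\DD'$ of prime divisors of $X$ not dominating $Y'$,
\[ (1+a)p\leq r-\sum_{D\in\DD}(1-ae_D)\deg D-\frac{1+a}2\sum_{D\in\DD'}k(w_D)\deg D. \]

{\rm (iii)} $q(\FF'/\FF)\leq\ip PP+\sum_{D\in\DD}\ip DD$.

{\rm (iv)} If $a=1/t_j$ and $j+1<n$, then $\FF'$ and the pair $(Y',\Delta')$ of Theorem \ref{known}{\rm (v)} form a quotient of level $j+1$.
\end{prop}

\begin{proof}
(\ref{step}.1) \emph{The foliation.} Since $\OO_X\subset\VV$ is saturated of degree zero, $\GG'\cap\OO_X=0$. Let $\widetilde\GG\subset\EE(\varphi^*\NN)$ be the inverse image of $\GG'$. The bracket induces an $\OO_X$-linear map $\FF\otimes\GG'\to\VV/\GG'$, which vanishes by (Q1) and comparison of slopes. As $\GG'$ has rank one, $\widetilde\GG$ is closed under the bracket. The saturation $\FF'$ of its image in $\TT_X$ is thus a foliation of rank $j+1$ with $\mu_{\min}(\FF')>0$. By Theorem \ref{known}(iii), it is defined by $\pi\circ\varphi$ for a fibration $\pi:Y\to Y'$ with general fiber $\PP^1$. We continue to write $\NN$ for its pullback to the blown-up $Y$. It has positive degree on the fibers.

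Comparing the ramification formulas for $\varphi$, $\pi$ and $\pi\circ\varphi$, we obtain
\begin{equation}\label{rel}
c_1(\FF'/\FF)=-\varphi^*K_\HH-\sum_{w_D\ {\rm horizontal}}(e_D-1)D.
\end{equation}

(\ref{step}.2) \emph{The section.} Let $\sigma$ be a nonzero rational section of $\NN$, and $\partial\neq0$ a derivation of $\C(Y)$ over $\C(Y')$. A rational section of $\VV$ is determined by its action on $\C(Y)\sigma$. In these terms $\GG'$ is generically spanned by an operator
\[ \nabla_\partial:g\sigma\mapsto(\partial g+hg)\sigma,\qquad h\in\C(X). \]
Its bracket with $\xi\in\FF$ acts as multiplication by $\xi(h)$ and belongs to $\GG'$, hence vanishes. So $h\in\C(Y)$, and $\nabla$ is a rational connection on $\NN$ along the fibers of $\pi$. It has a pole along some horizontal prime divisor, because $\NN$ has nonzero degree on the fibers.

We claim that $\GG'\to\FF'/\FF$ vanishes along $D$ whenever $w_D$ is such a pole. Choose $\sigma$ to generate $\NN$ at $w_D$, let $u$ be a local equation of $w_D$, and normalize $\partial$ by $\partial u=u$. The pole means that $w_D(h)\leq0$. Let $g\nabla_\partial$ generate $\GG'$ at the generic point of $D$. Then $gh$ is regular there, so $\ord_Dg\geq0$. The symbol of this generator therefore sends $u$ to a function of order at least $e_D$. But $D$ dominates $Y'$, so $\FF'$ has a local section transversal to $D$. This section sends $u$ to a function of order $e_D-1$, which proves the claim.

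Let $Z$ be the reduced sum of all horizontal prime divisors which are poles of $\nabla$ or have $A>1$. By (Q3), no divisor of X lies over those with $A>1$. Define $\DD$ and $P$ using all components of $Z$. The claim gives $p\geq\deg\GG'>0$, while (\ref{rel}) gives
\begin{equation}\label{P}
P=-\varphi^*(K_\HH+Z)-{\sum}'(e_D-1)D.
\end{equation}
Here $\sum'$ runs over the $D$ for which $w_D$ is horizontal and not contained in $Z$. If $Z$ had degree at least two on the fibers, then $K_\HH+Z$ would be pseudo-effective by Theorem \ref{known}(iv), and so $p\leq0$. Hence $Z$ is a prime divisor of degree one. All other horizontal divisors have $A\leq1$, so (S) and (i) hold.

(\ref{step}.3) \emph{Proof of} (ii). We have $\varphi^*B=\sum'e_D(1-A(w_D))D$. Pull back Lemma \ref{convex}(iii) and use (\ref{P}). Since $a(e_D-1)\geq0$, we get
\[ (1+a)p\leq\deg\varphi^*M+{\sum}'(1-e_DA(w_D))\deg D-\frac{1+a}2\sum_{D\in\DD'}k(w_D)\deg D. \]
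Now (ii) follows from (\ref{ram}) and (Q3).

(\ref{step}.4) \emph{Proof of} (iii). Choose $\sigma$ so that the horizontal part of its divisor is a positive multiple of $Z$. Let $\VV'\subset\VV$ be the inverse image of $\FF'/\FF$, so that $q(\VV')=q(\FF'/\FF)$. Consider the $\OO_X$-linear map
\[ \VV'\to\C(X),\qquad \zeta\mapsto\zeta(\sigma)/\sigma. \]
The components of $\varphi^*\dv\sigma$ outside $\DD$ do not dominate $Y'$, so they are $\FF'$-invariant. By logarithmic differentiation, the image is contained in the subsheaf $\mathcal J=\OO_X+\sum_{D\in\DD}\OO_X(D)$ of $\C(X)$. The image contains $\OO_X$, and has a pole along every $D\in\DD$ because $\FF'$ is generically transversal to $D$. So it equals $\mathcal J$ in codimension one.

From $\mathcal J/\OO_X\cong\bigoplus_{D\in\DD}\OO_D(D)$ we get $q(\mathcal J)=\sum_{D\in\DD}\ip DD$, and $q$ of the image is at most this number. The kernel is torsion-free of rank one with first Chern class $P$. This proves (iii).

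(\ref{step}.5) \emph{Proof of} (iv). Since $a\leq1$, Theorem \ref{known}(v) applies. Condition (Q2) follows from Proposition \ref{gap}(i). Condition (Q3) is inherited, because $eA'(w)\leq A(v)$ whenever $v$ restricts to $ew$.
\end{proof}

We need one numerical lemma. For $1\leq j\leq n$, put
\[ y_j=\frac{t_j^2}{t_j^2+t_j+1},\qquad \Phi_j=t_j^2\sum_{i=j}^{n-1}\frac1{s_i^2}. \]
Then $y_j>\frac12$, $0\leq\Phi_j\leq1$ and $\Phi_n=0$. For $j<n$ we have $\Phi_j=(t_j^2+\Phi_{j+1})/s_j^2$. Moreover $\tau_n=\frac14(1+\Phi_1)$. Since $n\geq3$, we have $\Phi_2\geq\frac{36}{49}$ and $\frac{232}{441}\leq\Phi_1\leq\frac59$.

\begin{lem}\label{num}
Let $1\leq j<n$.

{\rm (i)} $\psi(y_j)\leq\Phi_j$.

{\rm (ii)} If $p\geq r/2>0$, $b\geq0$, $p+b\leq r$ and $s_jp+b\leq t_jr$, then
\[ p^2+b^2+\Phi_{j+1}(r-p-b)^2\leq\Phi_jr^2. \]
\end{lem}

\begin{proof}
Write $t=t_j$ and $s=s_j$. We have $\psi(y_1)=\frac{225}{441}<\Phi_1$. For $j\geq2$, the inequality $\psi(y_j)\leq t^2/s^2$ is equivalent to $t^4\geq(2t+1)(t+1)^2$, which holds as $t\geq6$. This gives (i).

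In (ii), take $r=1$. The left side is convex in $(p,b)$, so it suffices to check the vertices
\[ \Bigl(\frac ts,0\Bigr),\quad\Bigl(\frac12,0\Bigr),\quad\Bigl(\frac12,\frac12\Bigr),\quad\Bigl(1-\frac1t,\frac1t\Bigr). \]
The first gives $\Phi_j$. The others give at most $\psi(1-1/t)$, which is at most $\psi(y_j)$ because $\frac12\leq1-1/t\leq y_j$.
\end{proof}

\begin{thm}\label{rankone}
If $\rk\GG=1$ and $\mu(\GG)>\frac5{12}$, then $q(\TT_X)\leq\tau_n$.
\end{thm}

\begin{proof}
We attach an index $j$ to the objects of Proposition \ref{step} at level $j$. Thus $r_j=\deg(\TT_X/\FF_j)\geq0$ and $r_0=1$.

(\ref{rankone}.1) \emph{The tower.} At level $0$, the proposition gives $p_0>\frac5{12}$ and $(1+a_0)p_0\leq1$. Since $a_0$ is a positive integer, $a_0=1$. As $X$ is smooth, $Z_0$ is then a divisor on $X$, and $\DD_0=\{Z_0\}$. We obtain a quotient of level $1$.

Suppose that we have reached level $j$, with $1\leq j<n$. If $\mu_{\max}(\VV_j)\leq y_jr_j$, we stop. Otherwise the maximal destabilizing subsheaf has rank one and positive degree, and Proposition \ref{step} gives $y_jr_j<p_j\leq r_j/(1+a_j)$. Thus $a_j<1/t_j+1/t_j^2$, and (Q2) forces $a_j=1/t_j$. We pass to level $j+1$, or stop with $\FF_n=\TT_X$ if $j+1=n$.

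Let $d$ be the level at which we stop, so that $1\leq d\leq n$. By Lemmas \ref{hn}(i) and \ref{num}(i),
\begin{equation}\label{last}
q(\TT_X/\FF_d)\leq\Phi_dr_d^2,
\end{equation}
where both sides vanish if $d=n$.

(\ref{rankone}.2) \emph{The divisors over the sections.} A member of $\DD_j$ dominates $Y_{j+1}$ but not $Y_j$, so the sets $\DD_j$ are disjoint. Let $D\in\DD_j$ with $1\leq j<d$. For $0\leq i\leq j$, write $\ord_D|_{\C(Y_i)}=e_iw_i$. The numbers $e_iA_i(w_i)$ are non-increasing in $i$. The first is $1$ and the last is $e_j/t_j$, so $e_j\leq t_j$.

If $e_j=t_j$, all these numbers equal $1$. Descending induction with Proposition \ref{gap}(ii) then gives $A_i(w_i)=1/t_i$ for $1\leq i\leq j$. In particular $e_1=2$. Let $k(D)$ denote the invariant of \S \ref{S4} for the first fibration $X\dashrightarrow Y_1$. We have shown that $D$ is of one of three types:

(I) $e_j\leq t_j-1$;

(II) $e_j=t_j$, $e_1=2$ and $k(D)\geq1$;

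(III) $e_j=t_j$, $e_1=2$ and $k(D)=0$.

Let $b_j$ and $h_j$ be the total degrees of the members of $\DD_j$ of types (I) and (II), respectively. The definition of $P_j$ and Proposition \ref{step}(ii) give
\begin{equation}\label{lin}
p_j>\frac{r_j}2,\qquad p_j+b_j+h_j+r_{j+1}\leq r_j,\qquad s_jp_j+b_j\leq t_jr_j
\end{equation}
for $1\leq j<d$. At level $0$, take for $\DD'$ the set of all divisors of type (II). We get
\begin{equation}\label{lin0}
r_1\leq1-p_0,\qquad \sum_jh_j\leq1-2p_0.
\end{equation}

(\ref{rankone}.3) \emph{Divisors of type} (III). Let $D^*$ be the sum of $Z_0$ and all divisors of type (III). Recall that $P_0=c_1(\FF_1)-Z_0$. The map $\FF_1|_{Z_0}\to\OO_{Z_0}(Z_0)$ is nonzero, so $\ip{P_0}{Z_0}\leq0$. Together with Lemma \ref{double}, this gives $\ip{P_0}{D^*}\leq0$. Also $0\leq\deg D^*\leq1-p_0\leq2p_0$. Hence
\[ \ip{P_0}{P_0}+\sum_{D\subset D^*}\ip DD\leq\ip{P_0-D^*}{P_0-D^*}\leq(p_0-\deg D^*)^2\leq p_0^2. \]
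Add Proposition \ref{step}(iii) over all levels $j<d$, and apply the Hodge index theorem to the remaining terms. With (\ref{last}), we obtain
\begin{equation}\label{total}
q(\TT_X)\leq p_0^2+\sum_{j=1}^{d-1}(p_j^2+b_j^2+h_j^2)+\Phi_dr_d^2.
\end{equation}

(\ref{rankone}.4) \emph{Conclusion.} By (\ref{lin}), $h_j^2+r_{j+1}^2\leq(r_j-p_j-b_j)^2$. So Lemma \ref{num}(ii) gives
\[ p_j^2+b_j^2+h_j^2+\Phi_{j+1}r_{j+1}^2\leq\Phi_jr_j^2+(1-\Phi_{j+1})h_j^2. \]
We have $(1-\Phi_{j+1})h_j\leq r_1/4$. For $j=1$ this follows from $1-\Phi_2\leq\frac{13}{49}$ and $h_1\leq r_1/2$. For $j\geq2$ it follows from $h_j\leq r_j/2\leq r_1/4$. Summing over $j$, and using (\ref{total}) and (\ref{lin0}), we find
\[ q(\TT_X)\leq p_0^2+\Phi_1(1-p_0)^2+\frac14(1-p_0)(1-2p_0). \]
The right side is convex in $p_0\in[\frac5{12},\frac12]$. At $\frac12$ it equals $\frac14(1+\Phi_1)=\tau_n$. At $\frac5{12}$ it equals $\tau_n-(15-26\Phi_1)/288$, which is smaller since $\Phi_1\leq\frac59$.
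\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (i)}]
Combine Proposition \ref{cases} with Theorems \ref{ranktwo} and \ref{rankone}.
\end{proof}

\section{Proof of the optimality}\label{S6}

The examples are crepant resolutions of weighted projective spaces. The required triangulations are known (cf.\ \cite{si}, \cite{ccjp}), and we recall the short argument.

\begin{lem}\label{tri}
The simplex $S_j=\{x\in\R_{\geq0}^j:\sum_{i<j}x_i/s_i\leq1\}$ has a regular unimodular triangulation.
\end{lem}

\begin{proof}
This is clear for $S_1=[0,2]$. The affine function $g(x)=t_j(1-\sum_{i<j}x_i/s_i)$ has integral coefficients and is non-negative on $S_j$. A regular unimodular triangulation of $S_j$ therefore yields one of the chimney polytope $\{(x,x_j):x\in S_j,\ 0\leq x_j\leq g(x)\}$ (cf.\ \cite{hpps}, Chapter 2). Now $S_{j+1}$ is obtained by attaching to the facet $x_j=g(x)$ the pyramid with apex $(0,\ldots,0,s_j)$. This pyramid has lattice height $s_j-t_j=1$, so coning from the apex preserves unimodularity. Lifting the apex sufficiently high preserves regularity.
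\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (ii)}]
Put $t=t_{n-1}$ and $\mathbf 1=(1,\ldots,1)\in\Z^{n-1}$. Let $\epsilon_0,\ldots,\epsilon_{n-2}$ be the standard basis. The vectors $v_i=s_i\epsilon_i-\mathbf 1$ have determinant $t(1-\sum_{i<n-1}1/s_i)=1$, and $\sum(t/s_i)v_i=\mathbf 1$. Let $Q\subset\R^n$ be the simplex with vertices $(v_i,0)$ and $(-\mathbf 1,\pm1)$. Its face fan defines
\[ \PP=\PP(2t/s_0,\ldots,2t/s_{n-2},1,1). \]
Every weight divides the sum $2t$, so $Q$ is reflexive. Moreover $Q$ is the union of two pyramids of height one over a translate of $S_{n-1}$. By Lemma \ref{tri}, it has a regular unimodular triangulation. Restricting this to $\partial Q$ gives a projective crepant resolution $X\to\PP$. In particular, $-K_X$ is nef and big.

The invariant prime divisors of $\PP$ satisfy $D_i\equiv x_i(-K_\PP)$, where
\[ (x_i)=\Bigl(\frac1{s_0},\ldots,\frac1{s_{n-2}},\frac1{2t},\frac1{2t}\Bigr). \]
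The class $c_2(X)$ is the sum of the invariant subvarieties of codimension two. Those not contracted in $\PP$ correspond to the unit segments in the edges of $Q$. An edge of lattice length $l$ contains $l$ such segments, and each of the corresponding subvarieties pushes forward to $l\,D_i.D_k$, where $i,k$ index the ends of the edge. The edge joining $(-\mathbf 1,\pm1)$ has length $2$, and all other edges have length $1$. Hence
\[ \frac{c_2(X).c_1(X)^{n-2}}{c_1(X)^n}=\sum_{i<k}x_ix_k+\frac3{4t^2}=\frac{1-\tau_{n-1}+t^{-2}}2<\gamma_n+\frac1{t^2}. \]
The last assertion of the theorem follows since $\gamma_n$ decreases to $\gamma$.
\end{proof}

In dimension three, a polarization other than $-K_X$ gives a better example.

\begin{prop}\label{three}
There are a smooth toric threefold $X$ with $-K_X$ nef and big, and a nef and big divisor $H$ on $X$, such that $c_2(X).H=\frac{38}{121}c_1(X)^2.H$. In particular, $3c_2(X)-c_1(X)^2$ is not pseudo-effective.
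\end{prop}

\begin{proof}
The fan of $\PP=\PP(11,7,3,1)$ has ray generators $\epsilon_1,\epsilon_2,\epsilon_3$ and $v=-(11,7,3)$. The weights are pairwise coprime, so its two-dimensional cones are smooth. Let $Q$ be the convex hull of $\epsilon_1,\epsilon_2,\epsilon_3$, $-(15,10,4)$ and $-(7,4,2)$. The last two points have midpoint $v$. The polar polytope of $Q$, translated by $(1,1,1)$, is
\[ \{x\in\R^3_{\geq0}:15x_1+10x_2+4x_3\leq30,\ 7x_1+4x_2+2x_3\leq14\}. \]
Its vertices are $(0,0,0)$, $(2,0,0)$, $(0,1,5)$, $(0,3,0)$ and $(0,0,7)$. So $Q$ is reflexive. The facets dual to the first three vertices contain $\{\epsilon_1,\epsilon_2,\epsilon_3\}$, $\{\epsilon_2,\epsilon_3,v\}$ and $\{\epsilon_1,v\}$, respectively. Thus all six segments joining the ray generators of $\PP$ lie in $\partial Q$.

The common refinement of the fan of $\PP$ and the face fan of $Q$ is therefore a projective fan over a subdivision of $\partial Q$ into lattice polygons. Make star subdivisions at all lattice points of $\partial Q$. Since empty lattice triangles are unimodular, we obtain a smooth projective threefold $X$. It is crepant over the toric Fano variety of $Q$, so $-K_X$ is nef and big.

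No new ray lies in a two-dimensional cone of $\PP$, so $X\to\PP$ is an isomorphism outside finitely many points of $\PP$. Let $H$ be the pullback of a general very ample divisor, which avoids these points and the singular points. The Euler sequence on $\PP$ gives
\[ \frac{c_2(X).H}{c_1(X)^2.H}=\frac{3+7+11+21+33+77}{22^2}=\frac{38}{121}<\frac13. \qedhere \]
\end{proof}

\begin{rem}
Theorem \ref{main} determines the optimal constant which is independent of the dimension. It does not determine the exact constant in a fixed dimension. For threefolds, this lies between $\frac{1091}{3528}=0.3092\ldots$ and $\frac{38}{121}=0.3140\ldots$ by Proposition \ref{three}. We also leave open whether $\gamma$ works for terminal varieties, where the log discrepancies need not be integers.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ccjp} J.~B.~Caicedo, F.~Castillo, M.~Juhnke, G.~Poullot, Sylvester simplices: Triangulations and Ehrhart-theoretic aspects, arXiv:2609.23710.

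\bibitem{cp} F.~Campana, M.~P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ.\ Math.\ IH\'ES {\bf 129} (2019), 1--49.

\bibitem{dr} S.~Druel, On foliations with nef anti-canonical bundle, Trans.\ Amer.\ Math.\ Soc.\ {\bf 369} (2017), 7765--7787.

\bibitem{fi} S.~Filipazzi, On a generalized canonical bundle formula and generalized adjunction, Ann.\ Sc.\ Norm.\ Super.\ Pisa Cl.\ Sci.\ (5) {\bf 21} (2020), 1187--1221.

\bibitem{hpps} C.~Haase, A.~Paffenholz, L.~C.~Piechnik, F.~Santos, Existence of unimodular triangulations---positive results, Mem.\ Amer.\ Math.\ Soc.\ {\bf 270} (2021), no.\ 1321.

\bibitem{hjl} J.~Han, C.~Jiang, Y.~Luo, Shokurov's conjecture on conic bundles with canonical singularities, Forum Math.\ Sigma {\bf 10} (2022).

\bibitem{ijl} M.~Iwai, C.~Jiang, H.~Liu, Miyaoka type inequality for terminal threefolds with nef anti-canonical divisors, arXiv:2303.00268.

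\bibitem{ko} J.~Koll\'ar, Log surfaces of general type; some conjectures, Contemp.\ Math.\ {\bf 162} (1994), 261--275.

\bibitem{km} J.~Koll\'ar, S.~Mori, Birational Geometry of Algebraic Varieties, Cambridge Univ.\ Press, 1998.

\bibitem{la} A.~Langer, Semistable sheaves in positive characteristic, Ann.\ of Math.\ {\bf 159} (2004), 251--276.

\bibitem{liu} H.~Liu, Kawamata--Miyaoka type inequality for varieties with nef anticanonical divisor, arXiv:2608.26597.

\bibitem{ll} H.~Liu, J.~Liu, Kawamata--Miyaoka type inequality for $\Q$-Fano varieties with canonical singularities, arXiv:2308.10440.

\bibitem{myo} Y.~Miyaoka, The Chern classes and Kodaira dimension of a minimal variety, Adv.\ Stud.\ Pure Math.\ {\bf 10} (1987), 449--476.

\bibitem{nill} B.~Nill, Volume and lattice points of reflexive simplices, Discrete Comput.\ Geom.\ {\bf 37} (2007), 301--320.

\bibitem{ou} W.~Ou, On generic nefness of tangent sheaves, Math.\ Z.\ {\bf 304} (2023), no.\ 58.

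\bibitem{si} J.~Singh, Smooth Calabi-Yau varieties with large index and Betti numbers, arXiv:2502.07031.

\bibitem{xie} Q.~Xie, On pseudo-effectivity of the second Chern classes for smooth threefolds, arXiv:math/0402251.

\end{thebibliography}

\end{document}
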